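# Finitary isomorphism of finitely dependent processes on amenable graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spinka proved that a finite-valued finitely dependent process $X$ on a transitive amenable graph with uniquely centered balls is a finitary factor of an i.i.d. process of entropy less than $h(X)+\epsilon$. We remove the $\epsilon$ and allow countable alphabets. We also show that a non-constant $X$ is finitarily *isomorphic* to an i.i.d. process if and only if it almost surely has no symmetry. In particular, finitely dependent processes of equal entropy on $\mathbb Z^d$ are finitarily isomorphic, which answers a question of Spinka.

## 1. Introduction

Throughout, $G$ is an infinite, connected, locally finite, amenable graph with vertex set $V$ and root $o$, and $\Gamma$ is a transitive group of automorphisms of $G$. We write $d$ for the graph distance and $B_s(v)$ for the ball of radius $s$ about $v$.

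A *process* is a $\Gamma$-invariant random field $X=(X_v)_{v\in V}$ with a finite or countable alphabet. It is *$k$-dependent* if $X_A$ and $X_B$ are independent whenever $d(A,B)>k$, and *finitely dependent* if this holds for some $k$. Its entropy is $h(X)=\inf_F H(X_F)/|F|\in[0,\infty]$, where $F$ ranges over finite non-empty sets.

We say that $X$ is a *finitary factor* of $Y$ if $X\overset{d}{=}\Psi(Y)$ for a measurable $\Gamma$-equivariant map $\Psi$ with the following property: almost surely there is an $s$ such that $\Psi(y)_o=\Psi(Y)_o$ for every $y$ agreeing with $Y$ on $B_s(o)$. A *finitary isomorphism* is such a map with an almost sure inverse that is also finitary.

### Previous results

* On $\mathbb Z$ with translations, finite-valued i.i.d. processes of equal entropy are finitarily isomorphic (Keane and Smorodinsky [4]). Smorodinsky [8] extended this to finitely dependent processes, and Meyerovitch and Spinka [6] to countable alphabets.
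* Suppose $G$ has *uniquely centered balls*, meaning $B_s(u)\ne B_s(v)$ for all $s$ and all $u\neq v$. Spinka [9, Theorem 1.2] proved that a finite-valued finitely dependent $X$ is a finitary factor of an i.i.d. process of entropy less than $h(X)+\epsilon$. He asked whether every stationary finitely dependent process on $\mathbb Z^d$ is finitarily isomorphic to an i.i.d. process [9, Open problem 3].
* The strongest general result I know is due to Meyerovitch and Spinka [6]. If $X$ is a countable-valued finitary factor of an i.i.d. process, then there is an auxiliary process $X'$ with $H(X'_o)\le\epsilon$ such that $(X,X')$ is finitarily isomorphic to an i.i.d. process. By an example of Gabor [3], $X'$ cannot be omitted in that generality.
* I.i.d. processes of equal entropy are known to be finitarily isomorphic when they are finite-valued and indexed by a countably infinite group (Seward [7]). When vertex stabilizers are non-trivial, this is proved in [6] for processes taking more than two values, and the two-valued case is left open there.

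### New results

Say that a vertex $w$ *separates $u$ from $v$* if no $\gamma\in\Gamma$ satisfies both $\gamma w=w$ and $\gamma u=v$. We assume throughout:

> **(H)** For all $u\ne v$, infinitely many vertices separate $u$ from $v$.

This holds for every $\Gamma$ if $G$ has uniquely centered balls, because then infinitely many $w$ have $d(u,w)\neq d(v,w)$. It also holds for a group acting on any of its Cayley graphs.

The *$s$-type* $T_s(v)$ of a vertex $v$ in a configuration $z$ is the $\Gamma$-orbit of the pair $(v,z|_{B_s(v)})$. Write $u\equiv v$ if $T_s(u)=T_s(v)$ for all $s$. A process is *free* if almost surely $u\not\equiv v$ for all $u\neq v$. Equivalently, almost surely no non-identity element of the closure of $\Gamma$ preserves the configuration. Non-constant i.i.d. processes are free (Lemma 3).

**Theorem A.** *Let $X$ and $Y$ be finitely dependent processes, with $Y$ free.*

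1. *If $h(X)\le h(Y)$, then $X$ is a finitary factor of $Y$.*
2. *If $h(X)=h(Y)$ and $X$ is also free, then $X$ and $Y$ are finitarily isomorphic.*

**Corollary B.** *Every finitely dependent process $X$ is a finitary factor of every i.i.d. process of entropy at least $h(X)$. If $X$ is non-constant, it is finitarily isomorphic to an i.i.d. process if and only if it is free.*

**Corollary C.** *Let $G=\mathbb Z^d$, and let $\Gamma$ be any transitive group of automorphisms, such as the translations or the full automorphism group. Any two finitely dependent processes of equal entropy are finitarily isomorphic.*

**Corollary D.** *Let $\Gamma$ be an infinite finitely generated amenable group acting on a Cayley graph. Two finitely dependent processes are finitarily isomorphic if and only if they have the same entropy and the same kernel $K(X)=\{g: gX=X\text{ a.s.}\}$.*

Corollary B gives the optimal entropy in the full setting of [9, Theorem 1.2]. Corollary C answers Spinka's question. Theorem A also settles the two-valued case of [6] on amenable graphs with uniquely centered balls.

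Some hypothesis like (H) is necessary, by the example in [9, Section 7]. Freeness is not automatic: on $\mathbb Z\times\mathbb Z/2$, copy one i.i.d. sequence to both rows. We prove no bound on the coding radius.

### Method and credits

We build a sequence of joinings of $X$ and $Y$ with decreasing supports. At each stage we replace the joining, on large tiles, by an extreme point of a polytope of couplings. The tiles must be read from the processes themselves, since external randomness costs entropy. However, conditioning on such a tiling usually destroys finite dependence. The main new tool is a *blind tiling* (Lemma 4), which covers almost every vertex and is determined without looking at or near its own tiles.

The extreme point argument is a form of the marriage lemma of [4]. Alternating between partial processes of interlaced entropies also comes from [4] and [6]. Labelling types at random is a device of Abért and Weiss [1].

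## 2. Preliminaries

Logarithms are to base 2. Let $\Delta$ be the degree of $G$, and put $B_s=B_s(o)$ and $b_s=|B_s|$. Then $b_s>s$ and $b_{s+t}\le b_sb_t$. Put
$$F^{+r}=\{v:d(v,F)\le r\},\qquad F^{-r}=\{v:B_r(v)\subset F\}.$$
A finite non-empty $F$ is *$\delta$-Følner* if its edge boundary satisfies $|\partial F|\le\delta|F|$. In that case $|F|\ge1/\delta$ and $|F^{+r}\setminus F^{-r}|\le 2b_r\delta|F|$.

A *block map* is an equivariant map, defined on all configurations, whose output at $v$ depends only on the input in a ball of fixed radius about $v$. Its image is a *block factor*. Block factors of finitely dependent processes are finitely dependent. A process with a free block factor is free. We identify subsets of $V$ with their indicators.

We use three known facts.

* $H(X_F)/|F|\to h(X)$ as $|\partial F|/|F|\to0$ (see [6] and [9, Section 3.1]). Hence block maps do not increase entropy.
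* The mass transport principle holds: $\sum_vf(o,v)=\sum_vf(v,o)$ for every diagonally $\Gamma$-invariant $f\ge0$ (see [5, Chapter 8] and [9, Section 3.2]).
* For each $\delta>0$ there is a $\delta$-Følner set invariant under the stabilizer $\Gamma_o$ (Angel and Spinka [9, Lemma 4.2]).

Every finite $F$ contains at least $|F|/b_k$ points at mutual distances greater than $k$. So for a non-constant $k$-dependent $Z$ there is $c_Z>0$ such that
$$\mathbb P(Z_F=z)\le 2^{-c_Z|F|}\quad\text{for all finite }F\text{ and all }z. \tag{1}$$
In particular $h(Z)>0$.

Finally, consider an invariant random family of finite sets at mutual distances greater than 1, with union $A$. As in [9, Lemma 4.5],
$$\mathbb P(o\text{ lies in a member that is not }\delta\text{-Følner})\le\frac{\Delta}{\delta}\,\mathbb P(o\notin A). \tag{2}$$
Indeed, let each vertex of a member $C$ send mass $1/|C|$ to the outer endpoint of each edge of $\partial C$, and apply mass transport and Markov's inequality.

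## 3. Types and cells

**Lemma 1.** *Let $Z$ be non-constant and finitely dependent, and put $\pi(s)=\max_\tau\mathbb P(T_s(o)=\tau)$. Then $\pi(s)\,b_s^a\to0$ for every $a>0$.*

*Proof.* For finite $F\ni o$, let $n(F)$ be the number of distinct restrictions $\gamma|_F$ with $\gamma\in\Gamma_o$. We first show that for each $\eta>0$ there are $D$ and $F$ with
$$o\in F\subset B_D,\qquad n(F)\le2^{\eta|F|},\qquad b_D\le2^{\eta|F|}. \tag{3}$$

Fix $L\ge1$ and put $p=1/b_L$. Let $F\ni o$ be connected and $\delta$-Følner, with $\delta$ small in terms of $L$. Such a set exists because some component of a $\delta$-Følner set is $\delta$-Følner. Define three subsets of $F$.

* $S_0\ni o$ is a maximal subset with mutual distances greater than $2L$. Then $|S_0|\le p|F^{+L}|\le2p|F|$.
* $S_1$ contains each vertex independently with probability $p$.
* $S_2$ consists of those $u$ for which there is $v\in B_{4L}(u)\setminus\{u\}$ such that no vertex of $S_1$ separates $u$ from $v$.

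By (H), there is $R=R(L)$ such that $\mathbb P(u\in S_2)\le p/2$ for all $u\in F^{-R}$. So, for small $\delta$, some outcome has $|S|\le4p|F|$, where $S=S_0\cup S_1\cup S_2$.

If $\gamma\in\Gamma$ fixes $S$ pointwise, it moves each vertex of $F$ by at most $4L$. By the definition of $S_2$, it then fixes $F$ pointwise. Moreover, $S$ is connected by steps of length at most $5L$. Exploring $S$ from $o$ therefore gives $n(F)\le b_{5L}^{|S|}$. With $D=5L|S|$ we also have $F\subset B_D$ and $b_D\le b_{5L}^{|S|}$. Since $b_{5L}^{|S|}\le b_L^{20|F|/b_L}$, a large $L$ gives (3).

Now let $m=\lfloor s/(3D)\rfloor$. Place $m$ translates of $F$ with their roots $3D$ apart along a geodesic ray starting at $o$. They are disjoint, and their union $F'\subset B_s$ satisfies $n(F')\le(b_{3D}\,n(F))^m\le2^{4\eta m|F|}$. A given value of $T_s(o)$ allows at most $n(F')$ values of $Z_{F'}$. By (1) and (3),
$$\pi(s)\le2^{-(c_Z-4\eta)m|F|},\qquad b_s\le2^{3\eta(m+1)|F|}.$$
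Take $\eta<c_Z/(4+3a)$. ∎

Suppose $Z$ is non-constant and $k$-dependent, and put $j(v)=\lfloor d(o,v)/3\rfloor$. If $s\ge j(v)>k$, then $k$-dependence gives
$$\mathbb P\big(T_s(v)=T_s(o)\,\big|\,Z_{B_{j(v)}}\big)\le\pi(j(v)). \tag{4}$$
By Lemma 1, $\sum_v\pi(j(v))\le\sum_jb_{3j+2}\,\pi(j)<\infty$. In particular,
$$\kappa:=\sum_v\mathbb P(v\equiv o)<\infty .$$

**Lemma 2 (cells).** *Let $Z$ be finite-valued, non-constant and finitely dependent, and let $\epsilon,\delta>0$. There is a block map $z\mapsto A(z)\subset V$ with $\mathbb P(o\notin A(Z))<\epsilon$ such that, for every $z$, the components of $A(z)$ are $\delta$-Følner and of uniformly bounded diameter.*

We call these components *cells*.

*Proof.* By (2), we may ignore the Følner requirement and discard the offending components at the end.

Take a $\Gamma_o$-invariant Følner set $F\subset B_R$. Put $F_{\gamma o}=\gamma F$ and $F^*_v=\{w:v\in F_w\}$. Mass transport gives $|F_v^*|=|F|$ and $\sum_{v\sim o}|F_o^*\setminus F_v^*|=|\partial F|$. Hence $\sum_{v\sim o}|F_o^*\triangle F_v^*|=2|\partial F|$.

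Order the finitely many $t$-types uniformly at random, independently of $Z$. Let $\mathcal T_v$ be the set of $t$-types of vertices of $F_v^*$, and put $\ell(v)=\min\mathcal T_v$. Let $A_0$ be the set of $v$ such that $\ell$ is constant on $B_1(v)$. For $v\sim o$,
$$\mathbb P(\ell(o)\ne\ell(v)\mid Z)=\frac{|\mathcal T_o\triangle\mathcal T_v|}{|\mathcal T_o\cup\mathcal T_v|}\le\frac{|F_o^*\triangle F_v^*|}{|\mathcal T_o|}.$$
By Cauchy–Schwarz, $|F|^2/|\mathcal T_o|$ is at most the number of ordered pairs in $F_o^*$ with equal $t$-types. Therefore
$$\limsup_{t\to\infty}\mathbb P(o\notin A_0)\le2\kappa|\partial F|/|F|.$$

Suppose the component of $o$ in $A_0$ has diameter at least $2D$. Then $\ell(v)=\ell(o)$ for some $v$ with $d(o,v)=D$. So some $w\in F_o^*$ has the same $t$-type as some $w'$ with $|d(w,w')-D|\le2R$. As $t\to\infty$, the probability of this has limit superior at most
$$|F|\sum_{v:\,d(o,v)\ge D-2R}\mathbb P(v\equiv o).$$

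Let $A$ be the union of the components of $A_0$ of diameter less than $2D$. Choosing first $F$, then $D$, then $t$, makes $\mathbb P(o\notin A)$ arbitrarily small. Fix an ordering of the types that does at least as well as the average. Then $A$ is given by a block map. ∎

## 4. Beacons and blind tilings

Write $\mathbf 1_v$ for the configuration with a single 1, at $v$. A *beacon* is a $\{0,1\}$-valued finitely dependent process $\phi$ such that $\mathbb P(\phi=\mathbf 1_o\text{ on }K)>0$ for every finite $K$.

**Lemma 3.** *A finitely dependent process is free if and only if it has a block factor that is a beacon. In particular, beacons and non-constant i.i.d. processes are free.*

*Proof.* **A free process has a beacon factor.** Let $Z$ be free and $k$-dependent. By (4) and dominated convergence,
$$\sum_{v\in B_{3s}\setminus\{o\}}\mathbb P(T_s(v)=T_s(o))\to0\qquad(s\to\infty).$$
Fix $s\geq k$ for which this sum is at most $1/2$ and $2e\,\pi(s)b_{12s}\le1$. Then there is a type $\tau$ such that $\phi_v=1\{T_s(v)=\tau\}$ and $E=\{\phi=\mathbf 1_o\text{ on }B_{3s}\}$ satisfy $\mathbb P(E)\ge\frac12\mathbb P(\phi_o=1)>0$.

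The process $\phi$ is $3s$-dependent. So $\mathbb P(\phi_v=1\mid E)\le2\pi(s)$ for $v\notin B_{3s}$. Given $E$, the variable $\phi_v$ is independent of $\phi_Q$, where $Q=V\setminus B_{12s}(v)$. Indeed, $d(v,B_{3s}\cup Q)>3s$ if $d(o,v)>6s$, and $d(Q,B_{3s}\cup\{v\})>3s$ otherwise.

The Lovász local lemma [2] says that finitely many events of probability at most $p$, each mutually independent of all but at most $n$ of the others, can all be avoided with positive probability if $ep(n+1)\le1$. Applied under $\mathbb P(\cdot\mid E)$ to the events $\{\phi_v=1\}$ with $v\notin B_{3s}$, it shows that $\phi$ is a beacon.

**A beacon is free.** Let $\phi$ be a $k$-dependent beacon. Call $w$ *unique* if no other vertex $v$ has $v\equiv w$. We first show that $o$ is unique with positive probability. For $s>k$ put
$$K_v=B_{3s}(v)^{-s}\supset B_{2s}(v),\qquad E_v=\{\phi=\mathbf 1_v\text{ on }K_v\}.$$
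Suppose $E_o$ holds, $v\ne o$ and $v\equiv o$. Then $E_v$ holds, so $v\notin K_o$.

For any $v\notin K_o$, choose $z\in B_s(v)\setminus B_{3s}$. Then $d(z,K_o)>s$. So $B_{s-k}(z)$ is contained in $K_v$ and lies at distance greater than $k$ from $K_o$. By (1), $\mathbb P(E_v\mid E_o)\le2^{-c_\phi b_{s-k}}$. Use this bound when $d(o,v)<9s$, and (4) otherwise:
$$\mathbb P(o\text{ is not unique}\mid E_o)\le b_{9s}2^{-c_\phi b_{s-k}}+\sum_{d(o,v)\ge9s}\pi(j(v)).$$
The right side tends to 0, since $b_{9s}\le(b_kb_{s-k})^9$. As $\mathbb P(E_o)>0$, the claim follows.

The events $\{w\text{ is unique}\}$ all have the same positive probability. Approximating them by local events shows that their covariances tend to 0 with distance. By Chebyshev's inequality, any given infinite set almost surely contains a unique vertex.

Fix $u\ne v$. By (H), almost surely some unique vertex $w$ separates $u$ from $v$. If $u\equiv v$, choose $\gamma_s\in\Gamma$ sending $u$ to $v$ and the pattern on $B_s(u)$ to that on $B_s(v)$. Some value $w'$ of $\gamma_sw$ occurs infinitely often. Then $w'\equiv w$, so $w'=w$, which contradicts separation.

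For a non-constant i.i.d. process, the indicator of any symbol of positive probability is a beacon. ∎

Given a beacon $\phi$, define
$$M^\rho_v=1\{\phi=\mathbf 1_v\text{ on }B_\rho(v)\}. \tag{5}$$
If $\phi=\mathbf 1_o$ on $K^{+\rho}$, then $M^\rho=\mathbf 1_o$ on $K$. So $M^\rho$ is again a beacon, and is therefore free.

A *tile* is a finite, non-empty, linearly ordered set of vertices. A *tiling rule* assigns to every configuration $\omega$ a family $\mathcal I(\omega)$ of tiles, equivariantly. We require that the tiles have uniformly bounded diameter, and that whether $I\in\mathcal I(\omega)$ depends only on $\omega$ within a bounded distance of $I$.

**Lemma 4 (blind tilings).** *Let $W$ be finite-valued, finitely dependent and free. Let $r\ge1$ and $\delta,\epsilon>0$. There is a tiling rule such that:*

* **(T1)** *The tiles are $\delta$-Følner and at mutual distances greater than $r$.*
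* **(T2)** $\mathbb P(o\text{ lies in no tile of }\mathcal I(W))<\epsilon$.
* **(T3)** *If $I\in\mathcal I(\omega)$ and $\omega'=\omega$ outside $I^{+r}$, then $\mathcal I(\omega')=\mathcal I(\omega)$.*

*Proof.* By Lemma 3, a block map of some radius $r_0$ sends $W$ to a beacon. It suffices to prove the lemma for that beacon with $r+r_0$ in place of $r$. So assume that $W=\phi$ is a $k$-dependent beacon, and fix a small $\eta>0$.

*Step 1: a sparse certificate.* Given $N\subset V$, call $v$ *suspect* if no $u\in N\cap B_\rho(v)\setminus\{v\}$ has $\phi_u=1$. Put
$$O=N\cup\bigcup_{v\text{ suspect}}B_\rho(v).$$
If $N$ is Bernoulli percolation of density $\eta$, independent of $\phi$, then
$$\mathbb P(o\in O)\le\eta+b_\rho\big(1-\eta\,\mathbb P(\phi_o=1)\big)^{(b_\rho-1)/b_k}.$$
Fix $\rho$ so that this is less than $2\eta$, and put $M=M^\rho$. The event $\{o\in O\}$ depends only on $(\phi,N)$ in $B_{2\rho}$.

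*Step 2: making $N$ a function of $M$.* Since $M$ is free, there is $t$ such that, with probability greater than $1-\eta$, the vertices of $B_{2\rho}$ have distinct $t$-types in $M$. Let $\Sigma$ contain each $t$-type independently with probability $\eta$. Let $N$ be the set of vertices whose $t$-type in $M$ belongs to $\Sigma$.

Given any $\phi$ for which those types are distinct, $N\cap B_{2\rho}$ is Bernoulli percolation of density $\eta$. So $\mathbb P(o\in O)<3\eta$ on average over $\Sigma$. Fix a $\Sigma$ for which this bound holds. Now $M$, $N$ and $O$ are given by block maps of $\phi$.

*Step 3: $O$ certifies itself.* We claim that for arbitrary configurations $\phi,\phi'$,
$$\phi'=\phi\text{ on }O(\phi)\quad\Longrightarrow\quad M(\phi')=M(\phi)\text{ and }O(\phi')=O(\phi). \tag{6}$$
If $v$ is suspect for $\phi$, the two configurations agree on $B_\rho(v)$, so they give the same $M_v$. If $v$ is not suspect, both have a 1 at some $u\in N(\phi)\cap B_\rho(v)\setminus\{v\}$, so both give $M_v=0$. Thus $M$ is unchanged, and hence so is $N$. The suspects are determined by $N$ and $\phi|_N$, so $O$ is unchanged too.

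*Step 4: the tiles.* Apply Lemma 2 to $M$ to get cells that miss $o$ with probability less than $\eta$. Order the vertices of each cell by their $t'$-types in $M$, using a fixed order on types, and discard the cells that contain a tie. For large $t'$, freeness of $M$ shows that the union $A$ of the remaining cells has $\mathbb P(o\notin A)<2\eta$.

For each remaining cell $C$, give $I=C^{-r}\setminus O^{+r}$ the induced order. These sets are at mutual distances greater than $r$. Their union is $(A\setminus O)^{-r}$, which misses $o$ with probability at most $5\eta b_r$.

Let $\mathcal I$ consist of those sets $I$ that are $\delta$-Følner. Then (T1) holds, and (T2) follows from (2) if $\eta$ is small. Finally, $\mathcal I$ is a function of $(M,O)$, and $I^{+r}\cap O=\emptyset$ for every tile $I$. So (6) gives (T3). ∎

## 5. Factors of small topological entropy

Call a pattern $z$ on $F$ *$\eta$-typical* for $Z$ if
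$$2^{-(h(Z)+\eta)|F|}\le\mathbb P(Z_F=z)\le2^{-(h(Z)-\eta)|F|}.$$

**Lemma 5.** *Let $Z$ be finite-valued and finitely dependent, and let $\eta>0$. There are $c,\delta>0$ such that $\mathbb P(Z_F\text{ is not }\eta\text{-typical})\le2^{-c|F|}$ for every $\delta$-Følner $F$.*

*Proof.* We may assume $Z$ is non-constant and $k$-dependent. Put $h=h(Z)$ and take $\eta'$ much smaller than $\eta$. Apply Lemma 2 with $\epsilon=\eta'$, taking the cells $C$ so Følner that $H(Z_C)\le(h+\eta')|C|$ and $|C\setminus C^{-k}|\le\eta'|C|$.

Given $F$, fix one realization of $A$ with $|F\setminus A|\le\eta'|F|$. Let $K_1,\dots,K_m$ be the sets $C^{-k}$ for its cells $C\subset F$. These are deterministic sets of bounded diameter at mutual distances greater than $k$. If $F$ is sufficiently Følner, they cover all but $3\eta'|F|$ vertices of $F$.

Put $\xi(z)=-\sum_i\log\mathbb P(Z_{K_i}=z|_{K_i})$. Then $\xi(Z_F)$ is a sum of independent, uniformly bounded variables, and its mean lies between $(1-3\eta')h|F|$ and $(h+\eta')|F|$. Let $S$ be the set of patterns $z$ with $\big|\xi(z)-h|F|\big|\le\eta|F|/4$. By Hoeffding's inequality, $\mathbb P(Z_F\notin S)$ is exponentially small in $|F|$.

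Every $z\in S$ has $\mathbb P(Z_F=z)\le2^{-\xi(z)}\le2^{-(h-\eta)|F|}$. The patterns in $S$ have at most $2^{(h+\eta/4)|F|}$ restrictions to $\bigcup_iK_i$, so $|S|\le2^{(h+\eta/2)|F|}$. Hence the patterns in $S$ of probability less than $2^{-(h+\eta)|F|}$ have total probability at most $2^{-\eta|F|/2}$. Constant factors are absorbed because $|F|\ge1/\delta$. ∎

For a finite-valued process $U$, let $\mathcal L_F(U)$ be the support of $U_F$, and put
$$h_{\rm top}(U)=\lim_{\delta\to0}\ \sup_{F\ \delta\text{-Følner}}\frac{\log|\mathcal L_F(U)|}{|F|}.$$
For $A\subset V$, let $Z^A$ equal $Z$ on $A$ and the blank symbol $*$ elsewhere.

**Lemma 6.** *Let $(U,Z)$ be finite-valued, non-constant and finitely dependent. Put $g=h(U,Z)$ and $g_0=h_{\rm top}(U)$. For $0<\theta<1$ and $\eta>0$, there is a block factor $A\subset V$ of $(U,Z)$ with $\mathbb P(o\in A)\ge\theta$ and*
$$h(U,Z^A)\le\theta g+(1-\theta)g_0+\eta,\qquad h_{\rm top}(U,Z^A)\le\max(g,g_0)+\eta.$$

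*Proof.* Take $\eta'$ much smaller than $\eta$, and let $c$ be given by Lemma 5 for $(U,Z)$ and $\eta'$. By the definition of $h_{\rm top}$, there is $K$ such that
$$\log|\mathcal L_F(U)|\le(g_0+\eta')|F|+K|\partial F|\quad\text{for all finite }F. \tag{7}$$
Take $\delta$ small in terms of all these quantities. Lemma 2 gives $\delta$-Følner cells of diameter at most $D$ that cover $o$ with probability greater than $(1+\theta)/2$.

*Discarding atypical cells.* Discard the cells on which $(U,Z)$ is not $\eta'$-typical. The probability that $o$ lies in a discarded cell is at most $\sum_C2^{-c|C|}$, summed over connected $\delta$-Følner sets $C\ni o$.

We bound this sum by a standard comparison with site percolation of parameter $q=2^{-c/3}$. For small $\delta$, such a set $C$ is the open cluster of $o$ with probability at least $q^{|C|}(1-q)^{\delta|C|}\ge2^{-2c|C|/3}$. These probabilities sum to at most 1, so $\sum_C2^{-c|C|}\le2^{-c/(3\delta)}$. Thus the remaining cells cover $o$ with probability greater than $\theta$.

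*Adjusting the density.* List the $t$-types, and let $A_i$ be the union of the remaining cells that contain a vertex of one of the first $i$ types. The increments of $\mathbb P(o\in A_i)$ are at most $b_D\pi(t)$, which is less than $\eta'$ for large $t$. So some $A=A_i$ has $\theta\le\mathbb P(o\in A)\le\theta+\eta'$.

*Counting.* Let $F$ be sufficiently Følner. At most $\delta|F^{+D}|\le2\delta|F|$ edges inside $F$ have exactly one endpoint in $A$. These edges, together with one bit for each component of $F$, determine $A\cap F$. So the number of possible sets $A\cap F$ is at most
$$2^{|\partial F|}\sum_{i\le2\delta|F|}\binom{\Delta|F|}{i}\le2^{\eta'|F|}.$$

Fix $A\cap F$. Those of its components that are not adjacent to $V\setminus F$ are whole cells, so they carry typical patterns. Its other components lie in $F\setminus F^{-(D+1)}$, a negligible fraction of $F$. On $F\setminus A$ we use (7), with $|\partial(F\setminus A)|\le|\partial F|+2\delta|F|$. So, given $A\cap F$, the logarithm of the number of possible values of $(U,Z^A)_F$ is at most
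$$g|F\cap A|+g_0|F\setminus A|+2\eta'|F|.$$
Taking the expectation over $A\cap F$ gives the first bound, and taking the maximum gives the second. ∎

Call a finite-valued block factor $U$ of $X$ *small* if $h_{\rm top}(U)<h(X)$.

**Proposition 7.** *Let $X$ be non-constant and finitely dependent.*

1. *If $U$ is small, $\epsilon>0$ and $0\le a<h(X)$, then there is a small factor $U'=(U,\hat X)$ with $\hat X_v\in\{X_v,*\}$, $\mathbb P(\hat X_o=*)<\epsilon$ and $h(U')>a$.*
2. *If $X$ is free, it has a small free factor.*

We call $U'$ a *refinement* of $U$.

*Proof.* (1) Obtain $Z$ from $X$ by replacing all but finitely many symbols by $*$. As more symbols are kept, $h(Z)\to h(X)$. If $H(X_o)<\infty$, this follows from $h(X)\le h(Z)+H(X_o\mid Z_o)$. Otherwise it follows from $h(Z)\ge H(Z_o)/b_k$, where $X$ is $k$-dependent. Fix $Z$ with $\mathbb P(Z_o=*)<\epsilon/3$ and $h(U,Z)>a$.

By Fano's inequality, we can choose $\theta\in(0,1)$ with $1-\theta<\epsilon/3$ such that $h(U,Z^A)>a$ for every block factor $A$ with $\mathbb P(o\notin A)\le2(1-\theta)$.

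We have $h(U,Z)\le h(X)$ and $h_{\rm top}(U)<h(X)$. So the first bound of Lemma 6 gives $A$ with $h(U,Z^A)<h(X)$. The second bound, applied to $(U,Z^A)$, then gives $A'$ with $h_{\rm top}(U,Z^{A\cap A'})<h(X)$. Take $\hat X=Z^{A\cap A'}$.

(2) Take a beacon factor of $X$ and form the free process $M^\rho$ of (5). Its 1's are at mutual distances greater than $\rho$, so at most $|F^{+\rho}|/b_{\lfloor\rho/2\rfloor}$ of them lie in $F$. Thus $h_{\rm top}(M^\rho)\to0$ as $\rho\to\infty$, while $h(X)>0$. ∎

## 6. Local joinings

Let $X,Y$ be finitely dependent, with finite-valued block factors $U$ and $W$ respectively. A *joining* is a $\Gamma$-invariant coupling of $X$ and $Y$. Call it *$(U,W)$-local* if the following hold for some $r$, and hence for all larger $r$.

* **(L1)** Conditionally on $X$, the field $(Y,W)$ is $r$-dependent. For every finite $F$, the conditional law of $(Y,W)_F$ is a function of $U_{F^{+r}}$.
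* **(L2)** Conditionally on $Y$, the field $(X,U)$ is $r$-dependent. For every finite $F$, the conditional law of $(X,U)_F$ is a function of $W_{F^{+r}}$.

The independent joining is local. A local joining stays local, with a larger $r$, when $U$ or $W$ is refined.

Write $\lambda'\preceq\lambda$ if every $\lambda$-null event that depends on finitely many coordinates is also $\lambda'$-null.

**Proposition 8.** *Let $\lambda$ be $(U,W)$-local, with $W$ free and $h_{\rm top}(U)<h(W)$, and let $\epsilon>0$. There are a $(U,W)$-local joining $\lambda'\preceq\lambda$ and a block factor $\hat U$ of $W$ such that $\mathbb P(\hat U_o=*)<\epsilon$ and, $\lambda'$-almost surely, $\hat U_v\in\{U_v,*\}$ for all $v$.*

*Proof.* Write $\mathbb E$ for expectation under $\lambda$. Choose $r\ge1$ such that (L1) and (L2) hold and $W$ is $r$-dependent.

**Step 1: one tile.** Let $I$ be a tile. Consider functions $f(\alpha,\beta)\ge0$ that vanish off the $\lambda$-support of $(U_{I^{-r}},W_I)$ and satisfy
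$$\mathbb E[f(U_{I^{-r}},W_I)\mid W_I]=1,\qquad \mathbb E[f(U_{I^{-r}},W_I)\mid U_{I^{+r}}]=1. \tag{8}$$
These are $|\mathcal L_I(W)|+|\mathcal L_{I^{+r}}(U)|$ linear equations. The solutions form a compact polytope, which contains the indicator of the support. Choose a vertex $f$ of this polytope. It has at most as many non-zero coordinates as there are equations.

By the first equation, each $\beta\in\mathcal L_I(W)$ has at least one $\alpha$ with $f(\alpha,\beta)>0$. Call $\beta$ *ambiguous* if it has more than one. It follows that at most $|\mathcal L_{I^{+r}}(U)|$ patterns are ambiguous.

Put $\eta=(h(W)-h_{\rm top}(U))/3$. If $I$ is $\delta$-Følner with $\delta$ small, then $|\mathcal L_{I^{+r}}(U)|\le2^{(h(W)-2\eta)|I|}$. By Lemma 5, we can fix $\delta$ so that all $\delta$-Følner tiles satisfy
$$\mathbb P(W_I\text{ is ambiguous})\le2^{-c|I|}+2^{-\eta|I|}<\epsilon/2. \tag{9}$$

Choose $f$ for one tile in each $\Gamma$-orbit and transport it to the others. This is well defined, because an automorphism that preserves a tile and its order fixes it pointwise. Write $f_I$ for the random variable $f(U_{I^{-r}},W_I)$.

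By (L1), $\mathbb E[f_I\mid X]$ is a function of $U_{I^{+r}}$. By (L2), $\mathbb E[f_I\mid Y]$ is a function of $W_I$. So (8) gives
$$\mathbb E[f_I\mid X]=\mathbb E[f_I\mid Y]=1. \tag{10}$$

**Step 2: distant tiles cancel.** Let $\mathcal I=\mathcal I(W)$ be given by Lemma 4 with parameters $r$, $\delta$ and $\epsilon/(2b_r)$. For finite $F$ put
$$\Phi_F=\prod_{I\in\mathcal I:\ d(I,F)\le r}f_I,\qquad \Phi_\emptyset=1.$$
This is a bounded non-negative function of $(U,W)_{F^{+R}}$, for some $R$ independent of $F$. We take $R$ larger than $r$ plus the diameter of any tile.

We claim that for finite $F\subset F'$ and every bounded function $g$ of $(X,U,Y,W)_F$,
$$\mathbb E[g\Phi_{F'}\mid X]=\mathbb E[g\Phi_F\mid X],\qquad \mathbb E[g\Phi_{F'}\mid Y]=\mathbb E[g\Phi_F\mid Y]. \tag{11}$$

Only finitely many possible tiles $I$ satisfy $d(I,F')\le r<d(I,F)$. Inserting their factors one at a time writes $g\Phi_{F'}-g\Phi_F$ as a finite sum of terms $g'\cdot(f_I-1)$, where
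$$g'=g\cdot1\{I\in\mathcal I\}\prod_{J\in\mathcal S\cap\mathcal I}f_J$$
and $\mathcal S$ is a deterministic finite set of tiles not containing $I$.

The variable $g'$ is a function of finitely many coordinates of $(X,U,Y,W)$, all outside $I^{+r}$. There are three reasons.

* The set $F$ is disjoint from $I^{+r}$.
* By (T3), the event $\{I\in\mathcal I\}$ is determined by $W$ outside $I^{+r}$. On that event, so is the whole family $\mathcal I$.
* By (T1), on that event every other tile is disjoint from $I^{+r}$.

On the other hand, $f_I$ is a function of $(U,W)_I$. By (L1) and (L2), $g'$ and $f_I$ are conditionally independent given $X$, and also given $Y$. So (10) proves (11).

**Step 3: the new joining.** By (11), the formulas $\mathbb E'[g]=\mathbb E[g\Phi_F]$, for bounded functions $g$ of $(X,Y)_F$, define consistent probability distributions. Let $\lambda'$ be their Kolmogorov extension. It is $\Gamma$-invariant, and $\lambda'\preceq\lambda$.

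Taking $F=\emptyset$ and $g=1$ in (11) shows that $\lambda'$ has the same $X$- and $Y$-marginals as $\lambda$. Multiplying (11) by local functions of $X$, respectively $Y$, and integrating gives
$$\mathbb E'[g\mid X]=\mathbb E[g\Phi_F\mid X],\qquad \mathbb E'[g\mid Y]=\mathbb E[g\Phi_F\mid Y] \tag{12}$$
for every bounded function $g$ of $(X,U,Y,W)_F$.

If $g$ is a function of $(Y,W)_F$, then $g\Phi_F$ is a function of $(U,Y,W)_{F^{+R}}$. By (12) and (L1), $\mathbb E'[g\mid X]$ is a function of $U_{F^{+(R+r)}}$.

Now let $g_i$ be a bounded function of $(Y,W)_{F_i}$ for $i=1,2$, where $d(F_1,F_2)>2R+r$. Then $\Phi_{F_1\cup F_2}=\Phi_{F_1}\Phi_{F_2}$. Under $\lambda$, the variables $g_1\Phi_{F_1}$ and $g_2\Phi_{F_2}$ are conditionally independent given $X$. By (12),
$$\mathbb E'[g_1g_2\mid X]=\mathbb E'[g_1\mid X]\,\mathbb E'[g_2\mid X].$$
So $\lambda'$ satisfies (L1) with range $2R+r$. The same argument with the second identity in (12) gives (L2).

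**Step 4: decoding.** Suppose $I\in\mathcal I$ and exactly one $\alpha$ has $f(\alpha,W_I)>0$. Then put $\hat U=\alpha$ on $I^{-r}$. Put $\hat U=*$ everywhere else. This defines a block factor of $W$.

The event $\{I\in\mathcal I,\ f_I=0\}$ is $\lambda'$-null, because $\Phi_F$ vanishes on it whenever $F\supset I$. Hence $\hat U_v\in\{U_v,*\}$ for all $v$, $\lambda'$-almost surely.

By (T3) and the $r$-dependence of $W$, the event $\{I\in\mathcal I\}$ is independent of $W_I$. Also, if the tiles cover $B_r$, then $o\in I^{-r}$ for some tile $I$. So by (T2) and (9),
$$\mathbb P(\hat U_o=*)\le b_r\,\mathbb P(o\text{ lies in no tile})+\sum_{I\ni o}\mathbb P(I\in\mathcal I)\,\mathbb P(W_I\text{ is ambiguous})<\epsilon.\qquad∎$$

## 7. Proofs of the main results

**Proof of Theorem A.** The case of constant $X$ is trivial. Otherwise, start with the independent joining $\lambda_0$, a small free factor $W$ of $Y$, and a small factor $U$ of $X$. In case (1) take $U$ constant. In case (2) take $U$ free. These exist by Proposition 7, and refinements of free factors are free.

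At stage $n\ge1$, use Proposition 7 to refine $U$ so that it reveals $X_o$ with probability greater than $1-1/n$. Since $h_{\rm top}(U)<h(X)\le h(Y)$, we can then refine $W$ so that $h(W)>h_{\rm top}(U)$. Both factors remain small, and the current joining remains local. Proposition 8 gives a new local joining and a block map $\psi_n$ such that
$$\psi_n(Y)_o\in\{X_o,*\}\ \text{ almost surely},\qquad \mathbb P(\psi_n(Y)_o=*)<2/n. \tag{13}$$
In case (2), repeat this with the roles of $X$ and $Y$ exchanged, obtaining a block map $\psi_n'$. Call the joining at the end of the stage $\lambda_n$. Then $\lambda_n\preceq\lambda_{n-1}$.

The $\lambda_n$ have fixed marginals, so they are tight. Let $\lambda_\infty$ be a subsequential weak limit; it is a joining. The first event in (13) depends on finitely many coordinates, so it is clopen, and it has probability 1 under $\lambda_m$ for all $m\ge n$. The second statement in (13) concerns only the law of $Y$. Hence (13) holds under $\lambda_\infty$ for every $n$, and by invariance it holds at every vertex.

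Define $\Psi(y)_v=\psi_n(y)_v$ for the least $n$ for which this is not $*$, using a fixed symbol if there is no such $n$. This map is equivariant. By (13), such an $n$ exists almost surely. Then $\Psi(Y)_v$ is determined by finitely many block maps, so $\Psi$ is finitary. Also $X=\Psi(Y)$ almost surely under $\lambda_\infty$. This proves (1).

In case (2), the maps $\psi'_n$ likewise give a finitary $\Psi'$ with $Y=\Psi'(X)$ almost surely under the same joining. So $\Psi$ and $\Psi'$ are mutually inverse. ∎

**Proof of Corollary B.** The case of constant $X$ is trivial. Otherwise $h(X)>0$, so every i.i.d. process of entropy at least $h(X)$ is free by Lemma 3. Theorem A gives the first statement and the sufficiency of freeness.

Conversely, suppose $Y=\Psi(X)$ is a non-constant i.i.d. process with $\Psi$ finitary. Almost surely, each pattern $Y_{B_t(u)}$ is determined by $X$ on some ball about $u$. So $u\equiv v$ in $X$ implies $u\equiv v$ in $Y$. Since $Y$ is free, so is $X$. ∎

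In the last two corollaries $\Gamma$ is countable with finite vertex stabilizers. Freeness then means that $\mathbb P(\gamma X=X)=0$ for each $\gamma\ne\mathrm{id}$. We use the following observation.

> $(\ast)$ If $\mathbb P(X_{\gamma w}\ne X_w)\ge c>0$ for infinitely many $w$, then $\mathbb P(\gamma X=X)=0$.

Indeed, infinitely many of the pairs $\{w,\gamma w\}$ are far from one another, and the corresponding events are independent. For a non-constant $k$-dependent $X$, the hypothesis of $(\ast)$ holds whenever $\gamma$ moves infinitely many vertices by more than $k$.

**Proof of Corollary C.** The lattice has uniquely centered balls, so (H) holds. Its automorphisms are affine maps, and each $\gamma\neq\mathrm{id}$ has a power that moves infinitely many vertices by more than $k$. By $(\ast)$, every non-constant finitely dependent process is free, and Theorem A applies. Finitely dependent processes of entropy zero are constant, by (1). ∎

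**Proof of Corollary D.** Entropy and kernel are isomorphism invariants. For the converse, let $X$ be non-constant and $k$-dependent. Its kernel $K$ is a normal subgroup. It is finite, since $X_g=X_e$ almost surely forces $d(e,g)\le k$.

Let $g\notin K$. If $g$ has infinitely many conjugates, then $d(w,gw)=d(e,w^{-1}gw)>k$ for infinitely many $w$. Otherwise the centralizer of $g$ is infinite. In that case choose $w$ with $\mathbb P(X_{gw}\ne X_w)>0$; this probability is unchanged when $w$ is replaced by $zw$ with $z$ in the centralizer. In both cases $(\ast)$ gives $\mathbb P(gX=X)=0$.

So $X$ is constant on the cosets of $K$, and it descends to a free finitely dependent process on $\Gamma/K$ of entropy $|K|\,h(X)$. Given two processes with the same kernel and entropy, apply Theorem A on $\Gamma/K$ and lift the resulting isomorphism. ∎
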